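\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\af}{\mathfrak a}
\newcommand{\ef}{\mathfrak e}
\newcommand{\g}{\mathfrak g}
\newcommand{\mf}{\mathfrak m}
\newcommand{\nf}{\mathfrak n}
\newcommand{\rf}{\mathfrak r}
\newcommand{\s}{\mathfrak s}
\newcommand{\tf}{\mathfrak t}
\newcommand{\zf}{\mathfrak z}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\CL}{\operatorname{CL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

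\begin{document}

\title{Search bounds and unipotent conjugacy classes in arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the conjugator length of the unipotent elements in an irreducible lattice of higher rank grows either linearly or exponentially, and we give an algebraic criterion that decides between the two cases for each conjugacy class. For a Chevalley group over $\Z$, the growth is linear in types $A_n$, $F_4$, $G_2$ and exponential in all other types. This is deduced from a dichotomy for Masser's search bounds which holds for every arithmetic subgroup of a semisimple group and every rational representation. The stabilisers need not be reductive.
\medskip

\noindent MSC-class: 20G30 (Primary) 11F06, 20F10, 22E40 (Secondary)
\end{abstract}

\section*{Introduction}

Conjugacy in an arithmetic group can be decided by an algorithm of Grunewald and Segal~\cite{GS}. Their method does not tell how long the shortest conjugating element may be, a quantity known as conjugator length (see~\cite{BRS} for a survey). Its study for lattices of higher rank was begun by Sale. He obtained a linear bound for unipotent elements lying in a common parabolic subgroup of a Hilbert modular group~\cite{Sa2}. In other semisimple groups he found conjugators of linear length between unipotent elements subject to a genericity condition~\cite{Sa1}, but those conjugators belong to the ambient Lie group. It remained open whether conjugate unipotent elements of a lattice have a conjugator of linear length in the lattice itself.

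In Diophantine terms, this asks for a polynomial search bound in the sense of Masser~\cite{Ma}. The classical instance of that problem is the equivalence of integral quadratic forms. Siegel~\cite{Si} gave an exponential bound for the transformation matrix, and Pell's equation shows that no polynomial bound exists in two variables. In three or more variables, a polynomial bound was conjectured by Masser and proved by Li and Margulis~\cite{LM} by means of homogeneous dynamics. Mohammadi, Salehi Golsefidy and Thilmany~\cite{MST} established related estimates for periodic orbits of groups whose radical is unipotent. The centraliser of a unipotent element, however, may have a torus as a quotient, and this torus may vary with the element even within a single geometric conjugacy class.

We shall determine the effect of that torus for arbitrary stabilisers. One might expect it to rule out a polynomial bound as soon as it has infinitely many units. This is false, and the correct condition involves the embedding of the stabiliser in the ambient group. The resulting answer to the question on unipotent elements depends on the lattice: it is affirmative for $\SL_n(\Z)$ with $n\ge3$, for $G_2(\Z)$ and for~$F_4(\Z)$, but negative for all other Chevalley groups of higher rank over~$\Z$. Over a ring of integers with infinitely many units, it is affirmative for $\SL_3$ and negative for~$\SL_4$.

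To state the results precisely, let $G\subset\SL_d$ be a connected semisimple group over $\Q$ and $\Gamma$ a subgroup of finite index in $G(\Z)=G\cap\SL_d(\Z)$. Every arithmetic subgroup of $G(\Q)$ has this form in a suitable basis. We write $\|g\|$ for the larger of the operator norms of $g$ and~$g^{-1}$. Let $V$ be a representation of $G$ over $\Q$ with a fixed basis. The height $\hgt v$ of $v\in V(\Q)$ is the least $H\ge2$ that bounds the common denominator of the coordinates of $v$ and the absolute values of the corresponding numerators.

Let $G^v$ be the stabiliser of $v$ and $E_v$ the identity component of the Zariski closure of $\Gamma\cap G^v$. We call $v$ \emph{resonant} if some irreducible algebraic representation of $G(\C)$ contains two eigenvectors of $E_v$ with different characters. This property depends only on the orbit $G(\Q)v$ and not on the choice of~$\Gamma$. Suppose that $v$ and $w$ have height at most $H$ and lie in the same $\Gamma$-orbit. Theorem~\ref{main} provides $\gamma\in\Gamma$ with $\gamma v=w$ and
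\[
\|\gamma\|\le
\begin{cases}
H^c&\text{if $v$ is not resonant,}\\
\exp(H^c)&\text{if $v$ is resonant,}
\end{cases}
\]
where $c$ depends only on $\Gamma$ and~$V$. It also shows that the second bound is optimal, up to the value of~$c$, on the $G(\Q)$-orbit of every resonant vector. We make no attempt to compute the exponents.

For a lattice of higher rank it follows that the conjugator length on a unipotent class is exponential if the class contains a resonant element and linear otherwise (Theorem~\ref{unip}). In Theorem~\ref{split} we evaluate this criterion for all split groups over number fields.

\section{Prerequisites}

The letter $c$ stands for positive constants which depend only on $G$, $\Gamma$ and~$V$ and may change from one occurrence to the next. The word ``bounded'' has the same meaning. Given $H\ge2$, a rational vector, matrix or polynomial is called \emph{short} if its height is at most~$H^c$, and a rational subspace is called short if it has a short basis. An element $g\in\SL_d(\R)$ is called \emph{small} if $\|g\|\le H^c$. We put
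\[
\mu(g)=\min\{|gx|\mid x\in\Z^d,\ x\ne0\}.
\]
The superscripts $0$ and $\circ$ denote identity components in the Zariski and the real topology, respectively. Standard facts on arithmetic groups and on approximation are taken from chapters 4 and~7 of~\cite{PR}.

\subsection{Real points, recurrence and spectral gap}

We need three results from the literature. The first one can be found in~\cite{BR}.

\begin{theorem}\label{real}
Consider a real algebraic set defined by a bounded number of short polynomials of bounded degree in a bounded number of variables. Each of its connected components contains a point of norm at most~$H^c$.
\end{theorem}

The number of those components is bounded by a classical result of Milnor and Thom. The next statement is a case of Theorem~6.1 of~\cite{DM}.

\begin{theorem}\label{recur}
There is a compact set $\Omega\subset\SL_d(\R)$ with the following property. If $u_t$ is a unipotent one-parameter subgroup of $\SL_d(\R)$, if $\mu(x)\ge1/2$ and $t_0>0$, then the set of $t\in[0,t_0]$ with $u_tx\in\Omega\SL_d(\Z)$ has measure at least~$t_0/2$.
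\end{theorem}

Finally, we use property~$(\tau)$, whose proof was completed by Clozel~\cite{Cl} after work of Selberg, Kazhdan, Burger and Sarnak, among others. For the uniformity, see section~4 of~\cite{EMMV}.

\begin{theorem}\label{tau}
Let $\mathcal G$ be a simply connected, absolutely almost simple group over a number field~$F$, and let $\nu$ be an archimedean place such that $\mathcal G(F_\nu)$ is not compact. There are a compact set $B\subset\mathcal G(F_\nu)$ and $\varepsilon>0$, depending only on the Lie group $\mathcal G(F_\nu)$, such that
\[
\max_{b\in B}\|bf-f\|_2\ge\varepsilon\|f\|_2
\]
for all $f\in L^2(\mathcal G(\A_F)/\mathcal G(F))$ of mean value zero.
\end{theorem}

\subsection{Stabilisers}
\label{stab}

Let $v\in V(\Q)$ and $Z=G^v$. We choose a Levi decomposition $Z^0=RN$ over $\Q$ and write $R$ as an almost direct product $TS_cS$. Here $T$ is the connected centre, $S_c$ is the product of the almost $\Q$-simple factors whose groups of real points are compact, and $S$ is the product of the remaining ones. The torus $T$ is the almost direct product of a $\Q$-split torus $T_s$ and a $\Q$-anisotropic torus~$T_a$.

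Let $T_u$ be the identity component of the Zariski closure of~$T(\Z)$. As $T_a(\R)/T_a(\Z)$ is compact, $T_u$ is the smallest $\Q$-subtorus of $T_a$ for which $(T_a/T_u)(\R)$ is compact. In other words, it is generated by the Galois conjugates of the maximal $\R$-split subtorus of~$T_a$. Isogenies preserve arithmetic subgroups, so Borel's density theorem gives
\[
E:=E_v=T_uE',\qquad\text{where}\quad E'=SN.
\]
Both $E$ and $E'$ are normal in~$Z^0$, and $E'$ has no nontrivial characters. Lie algebras are denoted by the corresponding German letters.

\begin{lemma}\label{short}
If $\hgt v\le H$, then $R$ can be chosen so that the following holds.
\begin{enumerate}
\item[(i)] The Lie algebra $\s$, the members of the descending central series of $\nf$ and the subspaces $F_i(v)=\nf^i\Q^d$ are short.
\item[(ii)] The algebra $\mathcal A$ of rational matrices generated by $1$ and $\tf$ is short, and so are its idempotents.
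\item[(iii)] There is a small $g_0\in\SL_d(\R)$ such that $g_0\rf(\R)g_0^{-1}$ is stable under transposition.
\end{enumerate}
\end{lemma}
\begin{proof}
By Cramer's rule, kernels and images of short matrices are short, and a consistent short linear system has a short solution. The monic rational factors of a short polynomial are short. Hence the semisimple part of a short matrix and the idempotents of the algebra it generates are short. Moreover, a nonzero polynomial of bounded degree on a short subspace is nonzero at some short vector.

The algebra $\zf$ is the annihilator of~$v$, and $\nf$ is the radical of the trace form on~$\zf$. Thus the spaces in (i) other than $\s$ are short. The usual proof of Levi's theorem solves one linear system for each step in the derived series of the radical, and so it produces a short semisimple Levi subalgebra $\mf$ of~$\zf$. The centraliser of $\mf$ in $\zf$ is a solvable algebraic Lie algebra. A short regular element of it determines a short Cartan subalgebra, and the semisimple parts of a basis of the latter span the Lie algebra $\tf$ of a maximal torus of the radical of~$Z^0$. We take $\rf=\tf\oplus\mf$.

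The algebra $\mathcal A$ and the commutant of $\operatorname{ad}\mf$ in $\operatorname{End}\mf$ are short, commutative and semisimple. Each has a short generator and therefore short idempotents. This proves (ii) and shows that $\s$ is short. An element $g_0$ with the property in (iii) exists by Mostow's theorem. That property is expressed by short polynomial equations, so Theorem~\ref{real} applies.
\end{proof}

A set of tori in $\GL_d(\C)$ will be called \emph{bounded} if it meets only finitely many conjugacy classes. Conjugate subtori of the diagonal torus differ by a permutation of the coordinates. Hence a given torus contains only finitely many members of a bounded set. It follows that products of commuting tori from bounded sets, and the identity components of their intersections, again form bounded sets.

\begin{lemma}\label{tori}
\begin{enumerate}
\item[(i)] Let $v$ run through $V(\Q)$ and $\T$ through the maximal tori of~$G(\C)$. Then the tori $T_u$, the maximal tori of $S$ and of~$E$, and the tori $(\T\cap E)^0$ form a bounded set.
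\item[(ii)] For every bounded set of tori there is an integer $m>0$ with the following property. If a member $D\subset E$ of this set is defined over a field $k$ and $DE'=E$, then there is a $k$-homomorphism $\sigma:T_u\to D$ with $\sigma(t)\in t^mE'$ for all~$t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\T\cap Z$ is the common kernel of those weights of $\T$ in $V$ that occur in~$v$. So the tori $(\T\cap Z)^0$, among which are the maximal tori of~$Z$, form a bounded set. The torus $T$ is cut out of a maximal torus of $R$ by roots, which are differences of weights in~$\C^d$. Its subtorus $T_u$ is determined by the permutations that the Galois group and complex conjugation induce on the weights of~$T$. The semisimple subgroups of $\SL_d(\C)$ fall into finitely many conjugacy classes. Every maximal torus of $E$ is $E$-conjugate to $T_uD_S$, where $D_S$ is a maximal torus of~$S$. Finally, if $D_Z$ is a maximal torus of $Z$ containing $(\T\cap Z)^0$, then $(D_Z\cap E)^0$ is a maximal torus of~$E$, and its intersection with $(\T\cap Z)^0$ has identity component $(\T\cap E)^0$. This proves~(i).

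Over the algebraic closure, we can conjugate $D$ into $T_uD_S$ without changing its map to $E/E'=T_uD_S/D_S$. This leaves finitely many configurations of character lattices, so (ii) holds over that field. The Galois group of $k$ acts on the characters of $D$ and $T_u$ by permuting their weights. The product of the boundedly many Galois conjugates of $\sigma$ is defined over~$k$, and we pass to a common multiple of the resulting exponents.
\end{proof}

\section{Reduction to a lattice of units}

In this section we assume that $\hgt v\le H$ and that $R$ and $g_0$ are as in Lemma~\ref{short}.

\subsection{The semisimple part}

Estimates of the following kind are the subject of \cite{LM} and~\cite{MST}. We include a proof, since $\Gamma$ need not be a congruence subgroup. The comparison of volume and height follows~\cite{EMV}, and the deformation in the last step goes back to \cite{KM} and~\cite{Ge}.

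\begin{lemma}\label{semisimple}
If $s\in S(\R)^\circ$ and $\mu(s)\ge1/H$, then $s\delta$ is small for some $\delta\in\Gamma\cap S(\R)^\circ$.
\end{lemma}
\begin{proof}
We may assume that $S\ne1$. The group $S_0=g_0S(\R)^\circ g_0^{-1}$ is stable under transposition. Up to orthogonal conjugacy there are only finitely many connected semisimple groups with this property, as one sees from the conjugacy of Cartan involutions and the polar decomposition. So we may regard $S_0$ as fixed and transport a fixed Haar measure to~$S(\R)$. Put $\Delta=S(\R)^\circ\cap\SL_d(\Z)$. The space $\mathcal Y=S(\R)^\circ/\Delta$ has finite volume and embeds into $\SL_d(\R)/\SL_d(\Z)$.

Let $\tilde S$ be the simply connected cover of~$S$. By strong approximation, $L^2(\mathcal Y)$ embeds into $L^2(\tilde S(\A)/\tilde S(\Q))$, which is a tensor product of boundedly many spaces as in Theorem~\ref{tau}. Hence there are a fixed $\varepsilon>0$ and a fixed compact symmetric set $B_0\ni1$ in the product of the non-compact simple factors of $S_0$ such that
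\begin{equation}\label{gap}
\max_{b\in B_1}\|bf-f\|_2\ge\varepsilon\|f\|_2,\qquad B_1=g_0^{-1}B_0g_0,
\end{equation}
for all $f\in L^2(\mathcal Y)$ of mean value zero.

We first show that $\vol\mathcal Y\le H^c$. A unipotent one-parameter subgroup projecting nontrivially to every non-compact simple factor is ergodic on $\mathcal Y$ by Moore's theorem and~\eqref{gap}. Birkhoff's theorem and Theorem~\ref{recur} show that at least half of the volume of $\mathcal Y$ lies in the image of~$\Omega$. By Chevalley's theorem, there is a representation of $\SL_d$ over~$\Z$, depending only on~$S_0$, in which $S$ is the pointwise stabiliser of its fixed space. That space is short because $\s$ is. So $S$ is the stabiliser of a short tuple $y$ of integral vectors. If $x\in S(\R)^\circ$ equals $\omega\gamma$ with $\omega\in\Omega$ and $\gamma\in\SL_d(\Z)$, then $\gamma y=\omega^{-1}y$ is one of at most $H^c$ integral tuples. If $x'=\omega'\gamma'$ yields the same tuple, then the element $\omega'\omega^{-1}$ of $S(\R)\cap\Omega\Omega^{-1}$ moves the image of $x$ to that of~$x'$. The set $S(\R)\cap\Omega\Omega^{-1}$ has measure at most~$H^c$, whence the claim.

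For $x\in S(\R)^\circ$, consider the lattice
\[
\Lambda_x=\Ad(g_0x)\bigl(\s\cap M_d(\Z)\bigr)
\]
in the Lie algebra $\s_0$ of~$S_0$, endowed with the Hilbert--Schmidt norm. Its covolume is at most~$H^c$. By Minkowski's theorem, $s$ is the product of a small element and an element of~$\SL_d(\Z)$. Hence we can choose $\eta=H^{-c}\le1/2$ so that the set
\[
\Theta=\{x\in S(\R)^\circ\mid |Y|\ge\eta\text{ for all nonzero }Y\in\Lambda_x\}
\]
contains $1$ and~$s$. It is right invariant under~$\Delta$.

If $x\in\Theta$, then $\Lambda_x$ has a basis of length at most~$H^c$. An element of $S_0$ that preserves $\Lambda_x$ and lies within $H^{-c}$ of the identity, for suitable~$c$, therefore fixes $\Lambda_x$ pointwise. It is then central and hence trivial. Consequently, if $U$ is a fixed bounded neighbourhood of $1$ in~$S_0$, the image of $g_0^{-1}Ug_0x$ in $\mathcal Y$ has relative measure at least~$H^{-c}$. Applying \eqref{gap} to characteristic functions minus their means, we see that multiplication by $B_1$ enlarges any set of relative measure at most $1/2$ by a factor of at least $1+\varepsilon^2/4$. After $c\log H$ steps, the sets obtained from $x$ and from $1$ must meet. Thus
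\[
\Theta\subset B\Delta,\qquad B=\{b\in S(\R)^\circ\mid\|b\|<H^c\}.
\]

Next we show that $\Theta$ is connected. The trace of a product of elements of $\Lambda_x$ is an integer, so it vanishes if all factors have norm less than~$1$. Such elements therefore generate an algebra of nilpotent matrices and lie in the nilradical of a minimal parabolic subalgebra of~$\s_0$. The Iwasawa decomposition provides a symmetric $A\in\s_0$ of bounded norm with $\langle[A,Y],Y\rangle\ge2|Y|^2$ on that nilradical. Using a partition of unity, we get a bounded smooth function $A(x)$ such that
\[
\langle[A(x),Y],Y\rangle\ge|Y|^2\qquad\text{for }Y\in\Lambda_x,\ |Y|\le1/2.
\]
Under the flow $\dot x=g_0^{-1}A(x)g_0x$, each nonzero lattice vector grows exponentially as long as its norm is at most~$1/2$. The forward flow thus preserves $\Theta$ and eventually moves any compact path into~$\Theta$. Hence $\Theta$ is connected.

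Let $\Delta_1$ be the group generated by $\Delta\cap B^{-1}B$. The open sets $B\Delta_1\delta$ with $\delta\in\Delta_1\backslash\Delta$ are disjoint, meet $\Theta$ and cover it, so $\Delta_1=\Delta$. As $\Gamma\cap\Delta$ has bounded index in~$\Delta$, each of its cosets contains a word of bounded length in these generators. Choose $\delta_0\in\Delta$ with $s\delta_0\in B$ and such a word $\delta_1$ in $\delta_0^{-1}(\Gamma\cap\Delta)$. Then $\delta=\delta_0\delta_1$ is as required.
\end{proof}

\subsection{The covering radius}

For each weight $\omega$ of $T$ in~$\C^d$, let $\chi_\omega$ be the determinant of $R$ on the weight space. We regard it as a character of $Z^0$ trivial on~$N$. These characters are permuted by the Galois group and do not depend on the choice of~$R$. The homomorphism
\[
\ell(z)=\bigl(\log|\chi_\omega(z)|\bigr)_\omega
\]
on $Z^0(\R)$ satisfies $|\ell(z)|\le d\log\|z\|$ in the maximum norm, because $\chi_\omega(z)$ is a product of eigenvalues of~$z$. We set
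\[
\Gamma_v=\Gamma\cap Z(\R)^\circ,\qquad
\af_v=\ell(T_a(\R)^\circ),\qquad
\mathcal L_v=\ell(\Gamma_v).
\]
The space $\af_v$ consists of those vectors in $\ell(Z(\R)^\circ)$ whose sum over each Galois orbit vanishes. For $\delta\in\Gamma_v$, the numbers $\chi_\omega(\delta)$ are algebraic units permuted by the Galois group, so $\mathcal L_v$ is a discrete subgroup of~$\af_v$. It is a lattice since $T_a(\R)/T_a(\Z)$ is compact. We denote its covering radius by~$\varrho_v$.

\begin{lemma}\label{reduce}
Let $z=rn$ with $r\in R(\R)^\circ$, $n\in N(\R)$ and $\mu(r)\ge1/H$. Then there is $\delta\in\Gamma_v$ such that
\[
\log\|z\delta\|\le c(\log H+|\ell(z)|).
\]
\end{lemma}
\begin{proof}
Write $r=tks$ with factors in $T(\R)^\circ$, $S_c(\R)^\circ$ and~$S(\R)^\circ$. Conjugation by $g_0$ turns $k$ into an orthogonal matrix and $t$ into a normal one. Hence $\|tk\|\le H^ce^{|\ell(z)|}$. Lemma~\ref{semisimple}, with $H\|tk\|$ in place of~$H$, yields $\delta_1\in\Gamma\cap S(\R)^\circ$ such that $r\delta_1$ satisfies the asserted bound. We have $z\delta_1=r\delta_1n'$ with $n'\in N(\R)$.

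Take a short basis $Y_1,Y_2,\dots$ of $\nf$ adapted to the descending central series. After multiplying it by a short integer, we may assume that $\exp Y_i\in\Gamma$. By induction along that series, $n'$ is the product of an element $\prod_i\exp(t_iY_i)$ with $0\le t_i<1$ and an element of $\Gamma\cap N$. The first factor is small.
\end{proof}

\begin{lemma}\label{upper}
If $w\in\Gamma v$ and $\hgt w\le H$, then $w=\gamma v$ for some $\gamma\in\Gamma$ with
\[
\log\|\gamma\|\le c(\log H+\varrho_v).
\]
\end{lemma}
\begin{proof}
Let $w=\gamma v$ with $\gamma\in\Gamma$. By Theorem~\ref{real}, the connected component of $\gamma$ in $\{g\in G(\R)\mid gv=w\}$ contains a small element~$g$. Then $z=g^{-1}\gamma$ lies in $Z(\R)^\circ$, and we write $z=rn$ as above.

The flag $F_i(v)$ is canonically attached to~$v$, so both $g$ and $\gamma$ map it to the flag~$F_i(w)$. Let $x\in\Z^d$ lie in $F_i(v)$ but not in~$F_{i+1}(v)$. Then $rx\equiv zx$ modulo the real span of~$F_{i+1}(v)$, whence
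\[
|rx|\ge\|g\|^{-1}\operatorname{dist}\bigl(\gamma x,F_{i+1}(w)\otimes\R\bigr)\ge H^{-c}.
\]
The last inequality holds because $\gamma x$ is an integral vector outside a short subspace. Thus $\mu(r)\ge H^{-c}$.

The minimal idempotents $e$ of $\mathcal A$ correspond to the Galois orbits of weights of~$T$. The spaces $e\Q^d$ are short and $R$-stable, so Minkowski's theorem gives $\bigl|\det(r|e\R^d)\bigr|\ge H^{-c}$. The product of these determinants is~$1$, hence they are also at most $H^c$ in absolute value. They are rational characters of $R$ and therefore depend only on the component $t_s$ of $r$ in~$T_s(\R)^\circ$. Since $t_s$ is a scalar on each $e\R^d$, we get $|\ell(t_s)|\le c\log H$.

Now $\ell(z)-\ell(t_s)\in\af_v$. Replacing $\gamma$ by a suitable element of $\gamma\Gamma_v$ and keeping~$g$, we may assume that $|\ell(z)|\le c\log H+\varrho_v$. The estimate for $\mu(r)$ holds for the new $\gamma$ as well. It remains to apply Lemma~\ref{reduce} with $H^c$ in place of $H$ and to note that $\gamma\delta=gz\delta$.
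\end{proof}

This bound has a converse. Let $\beta_v(M)$ be the least number $\beta\ge0$ such that every $w\in\Gamma v$ of height at most $M$ equals $\gamma v$ for some $\gamma\in\Gamma$ with $\log\|\gamma\|\le\beta$.

\begin{lemma}\label{lower}
We have $\varrho_v\le H^c$ and $\varrho_v\le c(\beta_v(H^c)+\log H)$.
\end{lemma}
\begin{proof}
Let $a\in T_a(\R)^\circ$ and $0\ne x\in\Z^d$. Choose a minimal idempotent $e\in\mathcal A$ with $ex\ne0$ and a short integral basis $b_1,\dots,b_f$ of the field~$e\mathcal A$. The norm of this field is a rational character of $T$ and hence trivial on~$T_a$. Thus $a$ fixes the nonzero integral vector $b_1x\wedge\dots\wedge b_fx$, which gives
\[
1\le|b_1ax\wedge\dots\wedge b_fax|\le(H^c|ax|)^f.
\]
So $\mu(a)\ge H^{-c}$. Lemma~\ref{reduce}, applied to the zero vector in place of~$v$, shows that $a=g\gamma$ with $g$ small and $\gamma\in\Gamma$. The vector $\gamma v=g^{-1}v$ is short, because $\Gamma$ preserves a lattice in~$V$. Since $Z(\R)$ has boundedly many components, $\gamma$ lies in one of at most $H^c$ cosets~$\gamma\Gamma_v$.

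Suppose that two decompositions $a=g\gamma$ and $a'=g'\gamma'$ lead to the same coset. Then $gg'^{-1}=a(\gamma^{-1}\gamma')a'^{-1}$ lies in $Z(\R)^\circ$, and
\[
\ell(a)-\ell(a')\equiv\ell(gg'^{-1})\pmod{\mathcal L_v}.
\]
The connected space $\af_v/\mathcal L_v$ is thus covered by $H^c$ sets of diameter at most $c\log H$, which proves the first inequality.

For the second one, write $\gamma v=\gamma_1v$ with $\log\|\gamma_1\|\le\beta_v(H^c)$ and replace $(g,\gamma)$ by $(g\gamma_1,\gamma_1^{-1}\gamma)$. Now the second factor lies in $\Gamma\cap Z$. The same argument covers $\af_v/\mathcal L_v$ by boundedly many sets of diameter at most $c(\beta_v(H^c)+\log H)$.
\end{proof}

\section{The size of the lattice of units}

\subsection{Resonant vectors}

If two eigenvectors of an integral matrix are $p$-adically close, then the eigenvalues are congruent. Resonance allows us to impose such congruences on the units. In this subsection the constants may depend on~$v$.

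\begin{lemma}\label{res}
If $v$ is resonant, then there are $a\in G(\Q)$ and $\kappa>1$ such that $\varrho_{a^kv}\ge\kappa^k$ for all large~$k$.
\end{lemma}
\begin{proof}
Let $y_1$, $y_2$ be eigenvectors of $E$ with characters $\chi_1\ne\chi_2$ in an irreducible representation~$U$. We may assume that these objects are defined over a number field which splits~$G$. Choose a prime $p$ such that this field embeds into $\Q_p$ and $G(\Q)$ is dense in~$G(\Q_p)$. The latter holds for almost all primes.

Consider the elements $a\in G(\Q_p)$ which have a simple eigenvalue on $U$ of strictly largest absolute value, and for which neither $y_1$ nor $y_2$ lies in the complementary invariant hyperplane. They form an open set. It is not empty, since by irreducibility it contains a generic conjugate of the value of a regular cocharacter at~$p$. We take $a\in G(\Q)$ in this set. The lines through $a^ky_1$ and $a^ky_2$ converge to the same line at a rate $O(\theta^k)$, where $\theta<1$.

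Put $\chi=\chi_1/\chi_2$ and $\Gamma_k=a^{-k}\Gamma a^k$. The group $\Gamma$ is relatively compact in $G(\Q_p)$, and $\Gamma\cap a^kEa^{-k}$ preserves the two lines. Comparing the eigenvalues, we obtain
\begin{equation}\label{congr}
|\chi(\delta)-1|_p=O(\theta^k)\qquad\text{for }\delta\in\Gamma_k\cap E.
\end{equation}
The group $\Gamma\cap T_u(\R)^\circ$ is Zariski dense in~$T_u$, on which $\chi$ is nontrivial. Hence it contains an element $\epsilon$ such that $\chi(\epsilon)$ is not a root of unity.

We use conjugation by $a^k$ to regard $\mathcal L_{a^kv}$ as a lattice in~$\af_v$. Suppose that it contains $j\ell(\epsilon)$ for some integer $j>0$, say $j\ell(\epsilon)=\ell(\delta)$ with $\delta\in\Gamma_k\cap Z^0$. By Kronecker's theorem, the numbers $\chi_\omega(\delta\epsilon^{-j})$ are roots of unity in a fixed number field. The image of $\delta$ in $(Z^0/E)(\Q)$ has finite and hence bounded order. Moreover, a power of $\chi$ is a monomial in the restrictions of the $\chi_\omega$ to~$E$. So there is an integer $m>0$, independent of $j$ and~$k$, such that $\delta^m\in E$ and $\chi(\epsilon)^{jm}=\chi(\delta^m)$.

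As $\chi(\epsilon)$ is a $p$-adic unit of infinite order, we have $|\chi(\epsilon)^{jm}-1|_p\gg1/j$. Now \eqref{congr} gives $j\gg\theta^{-k}$. The vector $\ell(\epsilon)$ and all the lattices $\mathcal L_{a^kv}$ lie in one lattice of~$\af_v$, since they come from units of a fixed number field. Therefore $\mathcal L_{a^kv}$ has covolume $\gg\theta^{-k}$ and covering radius $\gg\theta^{-k/d}$.
\end{proof}

\subsection{Non-resonant vectors}

Now let $v$ be non-resonant. We are going to show that $\varrho_v$ is bounded independently of~$v$, even though $T_u$ may be nontrivial. The units will be lifted to integral points of~$E$, first infinitesimally, then at each prime and finally over~$\Z$. In Knop's terminology~\cite{Kn2}, our assumption says that $E/E'$ acts on $G/E'$ by central automorphisms. The use of the enveloping algebra below is modelled on~\cite{Kn1}.

Fix a finite Galois extension $F_0$ of $\Q$ that splits~$G$. We identify cocharacters with their derivatives. Let $\Xi$ be the group of those elements of $\tf_u(\Q)$ that are linear combinations of cocharacters of $T_u$ with coefficients in the ring of integers of~$F_0$.

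\begin{lemma}\label{infin}
The torus $T_u$ splits over~$F_0$, so that $\Xi$ is a lattice in~$\tf_u(\Q)$. There is an integer $m>0$, independent of~$v$, such that every element of $m\Xi$ is congruent modulo $\ef'$ to an element of $\ef\cap M_d(\Z)$.
\end{lemma}
\begin{proof}
Since $E'$ has no nontrivial characters, $G/E'$ is quasi-affine. We have
\[
\C[G/E']=\bigoplus_\lambda V_\lambda^*\otimes V_\lambda^{E'},
\]
where $V_\lambda$ is the irreducible representation with lowest weight~$\lambda$. By assumption, $E$ acts on each nonzero space $V_\lambda^{E'}$ by a single character~$\psi_\lambda$, which is therefore defined over~$F_0$. The torus $E/E'$ acts faithfully on $\C[G/E']$, so the $\psi_\lambda$ generate its character group. This proves the first assertion.

A rational function on $G/E'$ that is invariant under a Borel subgroup $B_0$ is the quotient of two regular $B_0$-eigenfunctions of the same weight. These lie in the same summand, so the function is invariant under~$E/E'$. By Rosenlicht's theorem, the generic $B_0$-orbits are stable under~$E/E'$. This means that $E=(E\cap B)E'$ for a generic Borel subgroup $B$ of~$G(\C)$. Avoiding countably many further proper subvarieties, we choose $B$ so that no nonzero $V_\lambda^{E'}$ is contained in the $B$-stable hyperplane of~$V_\lambda$. Then $\psi_\lambda=\lambda$ on $E\cap B$.

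Let $\T$ be a maximal torus of $B$ containing a maximal torus $D$ of $E\cap B$. We have $D=(\T\cap E)^0$ and $DE'=E$. Let $\sigma$ and $m$ be as in Lemma~\ref{tori}(ii), let $\xi$ be a cocharacter of~$T_u$, and put $\xi'=\sigma\circ\xi$. Then $m\xi$ acts on $V_\lambda^{E'}$ by the scalar $\langle\lambda,\xi'\rangle$.

Let $W$ be the Weyl group and $\rho$ the half sum of the positive roots. For a linear form $\nu$ on the Lie algebra of~$\T$, write
\[
\prod_{w\in W}\bigl(x-\langle\nu,w\xi'\rangle\bigr)=\sum_jq_j(\nu)x^{|W|-j}.
\]
The polynomial $q_j$ is $W$-invariant and homogeneous of degree~$j$. By Harish-Chandra's isomorphism, there is a central element $z_j$ of the enveloping algebra $\mathcal U(\g)$, of order at most~$j$, which acts on $V_\lambda$ by $q_j(\lambda-\rho)$. Its symbol is the invariant polynomial on $\g^*$ extending~$q_j$. The element
\[
P=\sum_jz_j\bigl(m\xi-\langle\rho,\xi'\rangle\bigr)^{|W|-j}
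\]
annihilates every $V_\lambda^{E'}$. The regular functions on the quasi-affine variety $G/E'$ realise all finite jets at the base point, so $P\in\mathcal U(\g)\ef'$. By the Poincar\'e--Birkhoff--Witt theorem, the symbol of $P$ of degree $|W|$ vanishes on the annihilator of~$\ef'$.

We identify $\g^*$ with $\g$ by the trace form. If $Y\in\g$ is orthogonal to $\ef'$ and $Y'$ is a conjugate of its semisimple part in the Lie algebra of~$\T$, we conclude that
\[
m\tr(Y\xi)=\tr(Y'\cdot w\xi')\qquad\text{for some }w\in W.
\]
The right-hand side is an integral linear combination of the eigenvalues of~$Y$. So it is an algebraic integer if $Y$ lies in $\g(\Z)=\g\cap M_d(\Z)$.

For $\xi\in\Xi$, the linear form $m\tr(Y\xi)$ therefore takes values in $\Z$ on the primitive sublattice $\g(\Z)\cap\ef'^\perp$. Extend its restriction to an integral linear form on~$\g(\Z)$. The extension is represented by an element $A$ of the dual lattice, and $A-m\xi\in\ef'$. It remains to multiply $m$ by the index of $\g(\Z)$ in its dual.
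\end{proof}

By Lemmas \ref{tori} and~\ref{infin}, the $\Q$-torus $T_u$ together with its weights in $\C^d$ belongs to one of finitely many isomorphism types. In the next two proofs we may suppose that the type is fixed. Elements of $\Xi$ and of $T_u(\Q)$ can then be chosen independently of~$v$. Let $T_{u,p}$ be the maximal compact subgroup of~$T_u(\Q_p)$.

\begin{lemma}\label{local}
There is an integer $m_1>0$, independent of~$v$, such that the coset $t^{m_1}E'(\Q_p)$ meets $\SL_d(\Z_p)$ for all primes $p$ and all $t\in T_{u,p}$.
\end{lemma}
\begin{proof}
Let $\xi\in\Xi\otimes\Z_p$, and let $A\in\ef(\Q_p)\cap M_d(\Z_p)$ be congruent to~$m\xi$. Then $\exp(p^2A)$ lies in $\SL_d(\Z_p)$ and in $\exp(p^2m\xi)E'(\Q_p)$. The elements $\exp(p^2m\xi)$ form an open subgroup of $T_{u,p}$ that does not depend on~$v$. This settles any fixed finite set of primes.

For the other primes, consider a maximal torus $D$ of $E$ and a partition of its weights in $\C^d$ into blocks. Let $D'$ be the largest subtorus on which the weights in each block agree. The tori $D'$ form a bounded set. If $D'E'\ne E$, then there is a nontrivial character $\chi$ of $E/E'$ whose restriction to $D$ is an integral combination of differences of weights in the same block. Only finitely many configurations occur, so $\chi|_{T_u}$ can be taken from a fixed finite set of nontrivial characters. We fix $\xi\in\Xi$ on which none of their derivatives vanishes.

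Choose $A\in\ef\cap M_d(\Z)$ congruent to $m\xi$ and a maximal $\Q$-torus $D$ of $E$ whose Lie algebra contains the semisimple part $A_s$ of~$A$. Embed $\overline\Q$ into~$\overline\Q_p$, and put two weights of $D$ into the same block if their derivatives at $A_s$ have the same image in the residue field. The resulting torus $D'$ is defined over~$\Q_p$. If $D'E'\ne E$, then $d\chi(A_s)=m\,d\chi(\xi)$ vanishes in the residue field. It is one of finitely many nonzero algebraic integers, so this is impossible once $p$ exceeds a constant.

For such $p$, Lemma~\ref{tori}(ii) provides a homomorphism $\sigma:T_u\to D'$ over $\Q_p$ with $\sigma(t)\in t^{m'}E'$, where $m'$ is independent of $p$ and~$v$. The factors of the characteristic polynomial of $A$ belonging to different blocks are coprime over the residue field. Hence the projections onto the corresponding sums of weight spaces are polynomials in $A$ with $p$-adically integral coefficients. For $t\in T_{u,p}$, the matrix $\sigma(t)$ is a linear combination of these projections whose coefficients are units. Thus $\sigma(t)\in\SL_d(\Z_p)$.
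\end{proof}

\begin{lemma}\label{nonres}
If $v$ is not resonant, then $\varrho_v\le c$.
\end{lemma}
\begin{proof}
We can fix finitely many elements $\epsilon\in T_u(\Q)$, lying in $T_{u,p}$ for all~$p$, whose images $\ell(\epsilon)$ span~$\af_v$. These images have bounded norm. It suffices to show that a bounded positive multiple of each of them belongs to~$\mathcal L_v$.

By Lemma~\ref{local}, there are $s_p\in S(\Q_p)$ and $n_p\in N(\Q_p)$ such that $\epsilon^{m_1}s_pn_p\in\SL_d(\Z_p)$, and we may take $s_p=n_p=1$ for almost all~$p$. Let $e$ be the degree of the covering $\tilde S\to S$, which is bounded. Then $s_p^e$ lifts to $\tilde S(\Q_p)$. Since $\epsilon$ centralises~$S$, the $e$-th power of our element lies in $\epsilon^{m_1e}s_p^eN(\Q_p)$. Hence the open set of finite adelic points $y$ of $\tilde S\ltimes N$ for which $\epsilon^{m_1e}y$ is an integral matrix is not empty.

No almost $\Q$-simple factor of $\tilde S$ has a compact group of real points. By strong approximation, that open set contains a rational point. We obtain $\delta\in E\cap\SL_d(\Z)$ with $\ell(\delta)=m_1e\,\ell(\epsilon)$, and a bounded power of $\delta$ lies in~$\Gamma_v$.
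\end{proof}

\subsection{The dichotomy}

\begin{theorem}\label{main}
There is a constant $c$, depending only on $\Gamma$ and~$V$, such that the following holds for all vectors $v,w\in V(\Q)$ of height at most $H$ in the same $\Gamma$-orbit.
\begin{enumerate}
\item[(i)] There is $\gamma\in\Gamma$ with $\gamma v=w$ and $\|\gamma\|\le\exp(H^c)$.
\item[(ii)] If $v$ is not resonant, there is such a $\gamma$ with $\|\gamma\|\le H^c$.
\end{enumerate}
If $v_0$ is resonant, then there is $b>0$ such that, for all large~$H$, the set $G(\Q)v_0$ contains $\Gamma$-equivalent vectors $v$, $w$ of height at most $H$ for which every $\gamma\in\Gamma$ with $\gamma v=w$ satisfies $\|\gamma\|\ge\exp(H^b)$.
\end{theorem}
\begin{proof}
Assertions (i) and (ii) follow from Lemma~\ref{upper} combined with Lemmas \ref{lower} and~\ref{nonres}, respectively. For the last one, let $v_k=a^kv_0$ as in Lemma~\ref{res}. The height of $v_k$ grows at most exponentially in~$k$. By Lemma~\ref{lower}, there is $M>1$ such that $\hgt v_k\le M^k$ and $\beta_{v_k}(M^k)\gg\kappa^k$ for large~$k$. We take the largest $k$ with $M^k\le H$.
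\end{proof}

\section{Unipotent conjugacy classes}

\subsection{Conjugator length}

Suppose that $G$ is almost $\Q$-simple and of real rank at least two. By Margulis' arithmeticity theorem, this covers all irreducible lattices of higher rank in adjoint semisimple Lie groups that contain nontrivial unipotent elements. According to Lubotzky, Mozes and Raghunathan~\cite{LMR}, the word length of $\gamma\ne1$ with respect to a finite generating set of $\Gamma$ is comparable to $1+\log\|\gamma\|$.

Let $\mathcal C$ be a unipotent conjugacy class of $G(\C)$ that meets~$\Gamma$. We denote by $\CL_{\mathcal C}(n)$ the least number such that any two $\Gamma$-conjugate elements of $\mathcal C\cap\Gamma$ of word length at most $n$ have a conjugator in $\Gamma$ of at most that length. The maximum over the finitely many classes $\mathcal C$ is the \emph{unipotent conjugator length} of~$\Gamma$. A unipotent element of $G(\Q)$ is called resonant if its logarithm is resonant in the adjoint representation.

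\begin{theorem}\label{unip}
If $\mathcal C\cap\Gamma$ contains no resonant element, then $\CL_{\mathcal C}(n)\le cn$. Otherwise there is $b>0$ such that $e^{bn}\le\CL_{\mathcal C}(n)\le e^{cn}$ for all large~$n$.
\end{theorem}
\begin{proof}
The logarithm of a unipotent element of word length at most $n$ has height at most~$e^{cn}$, so the upper bounds follow from Theorem~\ref{main}. In the resonant case, that theorem provides $\Gamma$-equivalent nilpotent elements $X$, $X'$ of height at most $H$ all of whose conjugators have length $\gg H^b$. For a suitable integer $0<m\le H^c$, the elements $\exp(mX)$ and $\exp(mX')$ lie in~$\Gamma$. They belong to~$\mathcal C$, have length $O(\log H)$ and have the same conjugators as $X$ and~$X'$.
\end{proof}

In real rank one, the same statement holds with $1+\log\|\gamma\|$ in place of the word length. The following lemma makes the criterion explicit for most types. Note that $Z/Z^0$ acts on the characters of~$Z^0$.

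\begin{lemma}\label{crit}
\begin{enumerate}
\item[(i)] If $T(\Z)$ is finite, then $v$ is not resonant.
\item[(ii)] If a character of $Z^0$ differs on $T_u$ from one of its $Z(\C)$-conjugates, then $v$ is resonant.
\item[(iii)] If $v\in\g$ is nilpotent and the Weyl group of $G$ contains~$-1$, then some element of $Z(\C)$ inverts all characters of~$Z^0$. In this case $v$ is resonant if and only if $T(\Z)$ is infinite.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), the group $E$ has no nontrivial characters. For (ii), let $Z'$ be the group generated by $N$ and the derived group of~$R$. As $G/Z'$ is quasi-affine, the characters of $Z^0$ that occur on eigenvectors in irreducible representations generate all characters. So we may assume that the character in question has an eigenvector~$y$. Its conjugates occur on the vectors $zy$ with $z\in Z(\C)$.

For (iii), choose an $\mathfrak{sl}_2$-triple through $v$ with neutral element~$h$ and a maximal torus $D$ of its centraliser, which is a maximal torus of~$Z$. Let $M$ be the centraliser of~$D$, and let $\T\subset M$ be a maximal torus whose Lie algebra contains~$h$. An element $n$ that acts on $\T$ by inversion normalises~$M$. It maps our triple to a triple in the Lie algebra of $M$ with neutral element~$-h$, which is $M$-conjugate to~$h$. By Mal'cev's theorem (see chapter~3 of~\cite{CM}), the two triples are $M$-conjugate. Thus some element of $Mn$ fixes $v$ and inverts~$D$.
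\end{proof}

\subsection{Split groups}

Let $\mathcal G$ be a split almost simple group over a number field $K$ with ring of integers~$\mathcal O_K$, and let $G$ be its restriction of scalars to~$\Q$. We obtain resonant elements by varying a rational point in the prehomogeneous vector space attached to a nilpotent orbit.

\begin{lemma}\label{twist}
Consider a nilpotent orbit of $\mathcal G$ for which the component group of the centraliser acts nontrivially on the characters of its identity component. Then the orbit contains a resonant $K$-rational point.
\end{lemma}
\begin{proof}
By the Bala--Carter classification, the orbit has a $K$-point $X_0$ that is distinguished in a split Levi subalgebra. Its centraliser then has a $K$-split maximal torus. Complete $X_0$ to an $\mathfrak{sl}_2$-triple over $K$ with neutral element~$h$. Let $L$ be the centraliser of $h$ in $\mathcal G$ and $\g_2$ the eigenspace of $\operatorname{ad}h$ for the eigenvalue~$2$. The $L$-orbit $O$ of $X_0$ is open in~$\g_2$, and for $X\in O$ the group $L^X$ is a Levi factor of~$\mathcal G^X$ (see chapter~3 of~\cite{CM} and, for the rational structure, section~1.3 of~\cite{Ho}).

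Let $\mathcal T_X$ be the connected centre of~$(L^X)^0$. The cocharacter groups of these tori form an \'etale local system on $O$ with finite monodromy group~$\Pi$. Since $L$ is connected, the geometric monodromy group $\Pi_0\subset\Pi$ is the image of the component group, and so $\Pi_0\ne1$. By Hilbert's irreducibility theorem with weak approximation~\cite{Ek}, there is $X\in O(K)$ for which the Galois group of $K$ maps onto $\Pi$ and which is arbitrarily close to $X_0$ at the archimedean places. At those places $X$ is then conjugate to~$X_0$, so that $\mathcal T_X$ splits there.

Let $\mathcal T'\subset\mathcal T_X$ be generated by the images of $\pi-1$ for $\pi\in\Pi_0$. This is a nontrivial $K$-torus in which $\Pi_0$ has only finitely many fixed points. Hence it is $K$-anisotropic. Being split at the archimedean places, it has a unit $\epsilon$ of infinite order. For some $\pi\in\Pi_0$, the element $\pi(\epsilon)\epsilon^{-1}$ has infinite order too. A power of $\epsilon$ lies in~$T_u$, so Lemma~\ref{crit}(ii) applies.
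\end{proof}

\begin{theorem}\label{split}
Let $\Gamma\subset\mathcal G(K)$ be commensurable with $\mathcal G(\mathcal O_K)$, and suppose that the real rank of $G$ is at least two. The unipotent conjugator length of $\Gamma$ is bounded linearly if
\begin{enumerate}
\item[(i)] $\mathcal G$ is of type $A_1$, $A_2$, $F_4$ or~$G_2$, or
\item[(ii)] $\mathcal G$ is of type $A_n$ and $K$ is $\Q$ or an imaginary quadratic field.
\end{enumerate}
In all other cases it grows exponentially.
\end{theorem}
\begin{proof}
We use the description of centralisers in section~13.1 of~\cite{Ca}. In types $A_1$, $F_4$ and~$G_2$, the torus $T$ is trivial for every nilpotent element. In type~$A_n$, it is the restriction of scalars of a $K$-split torus, so $T(\Z)$ is finite if $\mathcal O_K^\times$ is. In these cases Lemma~\ref{crit}(i) applies. In type~$A_2$, the torus is nontrivial only for the partition~$[2,1]$. Then $N$ is a maximal unipotent subgroup of~$G$. It fixes only one line in each irreducible representation, which excludes resonance.

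Now let $\mathcal G$ be of type $A_n$ with $n\ge3$, and let $\epsilon\in\mathcal O_K^\times$ have infinite order. Resonance is unaffected by isogenies, as one sees by passing to Cartan powers, so we may take $\mathcal G=\SL_{n+1}$. Let $X$ be the Jordan matrix for the partition~$[n,1]$. Its centraliser preserves the planes $\operatorname{Ker}X$ and $\operatorname{Im}X^{n-2}$, which determine two eigenvectors in the exterior square of the standard representation. The element $\diag(\epsilon,\dots,\epsilon,\epsilon^{-n})$ acts on them by $\epsilon^{1-n}$ and~$\epsilon^2$. Hence $X$ is resonant.

For the remaining types we apply Lemma~\ref{twist} to the following orbits. The last column shows the reductive part of the centraliser in the classical group, or its identity component in the exceptional group.
\[
\begin{array}{lll}
B_n\ (n\ge2)\quad&[2n-1,1,1]\quad&\mathrm O_2\\
C_n\ (n\ge2)&[2,2,1^{2n-4}]&\mathrm O_2\times\Sp_{2n-4}\\
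D_n\ (n\ge4)&[3,3,1^{2n-6}]&\mathrm S(\mathrm O_2\times\mathrm O_{2n-6})\\
E_6&D_4(a_1)&\GL_1\times\GL_1\\
E_7&E_6(a_1)&\GL_1\\
E_8&D_7(a_2)&\GL_1
\end{array}
\]
In the classical cases a reflection inverts~$\mathrm{SO}_2$. For $E_7$ and $E_8$ the torus is inverted by Lemma~\ref{crit}(iii). In~$E_6$, the torus is the connected centre of a Levi subgroup of type~$D_4$. The normaliser of that subgroup acts on the torus through the symmetric group $S_3$ and preserves the subregular orbit~$D_4(a_1)$. So this action is induced by the centraliser as well. The theorem now follows from Theorem~\ref{unip}.
\end{proof}

\section{Examples}

We close with some cases in which the criterion can be read off from classical linear algebra.

\subsection{Symplectic group of rank~2}

Let $\Gamma=\Sp_4(\Z)$, and consider the elements
\[
u_\pm=\begin{pmatrix}1&\pm Y\\0&1\end{pmatrix},\qquad
Y=\diag(1,-q),\qquad q=5^{2k+1},
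\]
which belong to the partition $[2,2]$ and have word length~$O(k)$. A conjugator preserves the kernel of $u_\pm-1$, and its upper left block $g$ satisfies $gYg^t=-Y$. The first row of $g$ therefore solves $x^2-qy^2=-1$. Conversely, every solution yields the block $g=\left(\begin{smallmatrix}x&y\\qy&x\end{smallmatrix}\right)$ of a block diagonal conjugator.

The solutions are given by $x+y\sqrt q=\pm(2+\sqrt5)^j$, where $j$ is an odd multiple of~$5^k$ (cf.~\cite{La}). Thus $u_+$ and $u_-$ are conjugate in~$\Gamma$, but only by elements of length $\gg5^k$. In $\SL_4(\Z)$ they are conjugate by $\diag(1,1,-1,-1)$.

\subsection{Special linear groups of rank 2 and 3}

Suppose that $\mathcal O_K^\times$ is infinite. For the partition $[2,1]$ in $\SL_3(\mathcal O_K)$ as well as for $[3,1]$ in $\SL_4(\mathcal O_K)$, the centraliser is virtually an extension of a subgroup of finite index in $\mathcal O_K^\times$ by a unipotent group. By the proof of Theorem~\ref{split}, the conjugator length is linear on the first class and exponential on the second. So the torus alone does not determine the answer, and the condition on the Weyl group in Lemma~\ref{crit}(iii) cannot be dropped.

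\subsection{Unitary groups}

Let $G$ be obtained by restriction of scalars from the special unitary group of a Hermitian form over a CM field. The reductive part of the centraliser of a rational nilpotent element is the subgroup of determinant one in a product of unitary groups over the same field. Its centre has a compact group of real points, so $T(\Z)$ is finite. If the real rank is at least two, the unipotent conjugator length is therefore bounded linearly. The same conclusion holds for all forms of $F_4$ and~$G_2$, whether split or not, because there $T$ is trivial.

\end{document}
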